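\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[No invariant of finite rank is complete]{Topological quantum field theories and splicing: no invariant of finite rank is complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d$ we construct two non-homeomorphic irreducible integral homology spheres which are not distinguished by any invariant whose gluing pairing along tori has rank at most $d$. The pair depends only on $d$. The result applies to three-dimensional TQFTs over every field, semisimple or not. The same construction gives, for every $n$, two distinct oriented links which have the same $SU(N)$ Witten--Reshetikhin--Turaev invariants for all $N$ and all levels, whenever all components carry one and the same label with at most $n$ boxes.
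\end{abstract}

\maketitle

\section{Introduction}

Andersen and Ueno \cite{AU} identified the modular functor of $\mathfrak{sl}(N)$ conformal blocks with the one underlying the Witten--Reshetikhin--Turaev TQFT. Many further theories are now available, for instance from rational vertex operator algebras \cite{DW} and from non-semisimple modular categories \cite{DGGPR}. In this paper we ask whether any theory of this general kind, known or not, can classify $3$-manifolds. In dimension two the answer is yes, and there is even a faithful TQFT \cite{GPT}. We show that in dimension three the answer is no. The only property of a TQFT that we use is that gluing along a torus factors through a finite-dimensional vector space.

Let us recall what is known. Kania-Bartoszy\'nska \cite{KB} and Lickorish \cite{Li} used mutation to find distinct manifolds with the same $SU(2)$ invariants at all levels. Funar \cite{Fu} found torus bundles with the same Turaev--Viro invariants for all spherical fusion categories. His proof uses the congruence property of the torus representation of a modular category. These arguments depend on special features of the theories concerned. In the opposite direction, Calegari, Freedman and Walker \cite{CFW} proved that the universal pairing in dimension three has no null vectors. Thus the gluing axiom alone, without finite-dimensionality, forces no such coincidences among the states of a unitary theory.

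Let $Z$ be an invariant of oriented integral homology $3$-spheres with values in a field $k$. Its \emph{splice rank} is the rank of the matrix $Z(X\bowtie Y)$, where $X$ and $Y$ run through the exteriors of oriented knots in homology spheres and $\bowtie$ denotes splicing (see section \ref{sec:rank}). The invariant of a TQFT has splice rank at most the dimension of the space attached to the torus.

\begin{theorem}\label{Main}
For every $d\geq 1$ there are irreducible integral homology spheres $M_d$ and $M_d'$, not homeomorphic to each other with either orientation, such that
\[ Z(M_d)=Z(M'_d) \]
for every field $k$ and every $k$-valued invariant $Z$ of splice rank at most $d$.
\end{theorem}

The manifolds are explicit. Each consists of $2^d-1$ copies of the exterior of the Borromean rings and $2^d+1$ exteriors of pretzel knots. They differ by regluing one torus by $-1$.

The main idea is the following. In the $SU(2)$ theory the map $-1$ acts trivially on the space of the torus, so such a regluing is invisible. In a general theory it can be visible, since already the counting of homomorphisms to finite groups can detect that a knot is not invertible (see \cite{Ku}). However, the Borromean rings define a product on the space of the torus, and this product is alternating on the part which sees the map $-1$. Multiplication by a knot exterior therefore kills one dimension of that part. Repeating this $d$ times, as in Gaussian elimination, kills everything. On the topological side a sign survives all $d$ steps.

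We credit two earlier ideas. The sign is propagated along a tree by the same kind of parity gadget as in the graphs of Cai, F\"urer and Immerman \cite{CFI}. The use of satellites to turn the orientation of a knot into a difference between unoriented objects appears in Kuperberg's paper \cite{Ku}.

We get the following consequence in all dimensions.

\begin{corollary}\label{AllDim}
Let $n\geq 3$. Given finitely many $n$-dimensional oriented TQFTs with values in finite-dimensional vector spaces or super vector spaces, over any fields, there are two closed aspherical $n$-manifolds which are not homotopy equivalent and on which each of these TQFTs takes equal values.
\end{corollary}

The construction also applies to links. We say that an invariant $I$ of oriented links has \emph{twist order at most $d$} if there are scalars $c_0,\dots,c_d$, not all zero, such that $\sum_i c_iI(L_i)=0$ whenever $L_i$ is obtained from $L_0$ by inserting $i$ positive full twists at a fixed place in two equally oriented strands of one component. The invariant of an enhanced Yang--Baxter operator on a space of dimension $m$ has twist order at most $m^2$ \cite{Tu1}.

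\begin{theorem}\label{Links}
For every $d\geq1$ there is an oriented link $L_d\subset S^3$ with the following property. Reversing one specified component gives a link $L'_d$ which is not isotopic to $L_d$, even as an unordered oriented link, but $I(L_d)=I(L'_d)$ for every invariant $I$ of twist order at most $d$, over any field.
\end{theorem}

Let $\Gamma_{N,K}$ be the label set of the $SU(N)$ theory at level $K$, as in \cite{AU}.

\begin{corollary}\label{SUN}
Let $n\geq 1$ and $d=(2n)!$. Give every component of $L_d$ and $L'_d$ the zero framing and the same label $\lambda\in\Gamma_{N,K}$, where $\lambda$ has at most $n$ boxes. Then the two links have the same Witten--Reshetikhin--Turaev invariant, for all $N\geq2$ and $K\geq1$.
\end{corollary}

These results fall short of the strongest statements one would like to have. Our manifolds and link exteriors contain essential tori, and the method needs them. We do not decide whether some TQFT distinguishes all hyperbolic manifolds, whether some TQFT detects $S^3$, or whether some finite set of quantum invariants detects the unknot. Also, for the $SU(N)$ theories themselves Theorem \ref{Main} gives nothing new, because those theories do not see the orientation of a knot. What is new for them is Corollary \ref{SUN}.

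The paper is organized as follows. In section \ref{sec:rank} we define the splice rank and bound it for TQFTs. In section \ref{sec:product} we construct the Borromean product, and in section \ref{sec:elim} we prove the identity which it satisfies in finite rank. Theorem \ref{Main} and Corollary \ref{AllDim} are proved in section \ref{sec:mfds}. Links are treated in section \ref{sec:links}.

\section{Invariants of finite splice rank}\label{sec:rank}

\subsection{Knot manifolds and patterns}
Manifolds are smooth and oriented, and homology has integer coefficients. Let $T=\R^2/\Z^2$, with the standard basis $e_1,e_2$ of $H_1(T)$. We write $-1$ for the map $t\mapsto -t$, and $s$ for the orientation reversing involution $(x,y)\mapsto(y,x)$.

\begin{definition}
A \emph{knot manifold} is a compact $3$-manifold $X$ with the homology of a circle, together with an orientation preserving diffeomorphism $\varphi_X:T\to\partial X$, such that the image of $e_1$ generates $H_1(X)$ and the image of $e_2$ is zero.

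A \emph{pattern} is a knot manifold which is a solid torus, together with an oriented link in its interior.

An isomorphism is an orientation preserving diffeomorphism which respects the boundary parametrizations up to isotopy, and which respects the oriented links in the case of patterns.
\end{definition}

The exterior of an oriented knot in a homology sphere is a knot manifold. Here $e_2$ is the oriented Seifert longitude and $e_1$ is the meridian, oriented so that $\varphi_X$ preserves orientation. We parametrize the boundary tori of a link exterior in the same way.

\begin{definition}
The \emph{reverse} $\iota X$ of $X$ is the same manifold with the parametrization $\varphi_X\circ(-1)$. The \emph{splice} $X\bowtie Y$ is obtained from $X\sqcup Y$ by identifying $\varphi_X(t)$ with $\varphi_Y(s(t))$.
\end{definition}

The splice of two knot manifolds is a homology sphere, by the Mayer--Vietoris sequence. The splice of two patterns is an oriented link in $S^3$. Since $s$ is an involution which commutes with $-1$, we have
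\begin{equation}\label{splice}
X\bowtie Y\cong Y\bowtie X,\qquad \iota X\bowtie Y\cong X\bowtie\iota Y .
\end{equation}

\subsection{The state space of an invariant}
We treat two cases at once. In the first, $\K$ is the set of isomorphism classes of knot manifolds and $Z$ is a $k$-valued invariant of oriented homology spheres. In the second, $\K$ is the set of isomorphism classes of patterns and $Z$ is a $k$-valued invariant of oriented links in $S^3$.

For $X\in\K$ we define a function
\[ [X]:\K\to k,\qquad [X](Y)=Z(X\bowtie Y). \]
Let $V_Z\subset k^{\K}$ be the span of these functions. In the first case $\dim V_Z$ is the \emph{splice rank} of $Z$. In both cases we put
\[ \delta X=[X]-[\iota X]\in V_Z. \]
Thus $\delta X=0$ means that $Z(X\bowtie Y)=Z(\iota X\bowtie Y)$ for all $Y\in\K$.

\begin{proposition}\label{TQFTrank}
Let $Z$ be the closed manifold invariant of a three-dimensional TQFT which assigns to $T$ the vector space or super vector space $V(T)$. Then the splice rank of $Z$ is at most the total dimension of $V(T)$.
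\end{proposition}

\begin{proof}
A knot manifold $X$ determines a vector $v_X\in V(T)$, and a knot manifold $Y$, attached by $s$, determines a linear form $w_Y$ on $V(T)$. The gluing axiom \cite{At} gives $Z(X\bowtie Y)=w_Y(v_X)$. Hence the matrix $Z(X\bowtie Y)$ factors through $V(T)$.
\end{proof}

\begin{remark}
The proof uses only the formula $Z(X\bowtie Y)=w_Y(v_X)$. It therefore applies to theories defined only on connected surfaces. It also applies to theories with values in any $k$-linear symmetric monoidal category with $\End(\mathbf 1)=k$, with the bound $\dim\Hom(\mathbf 1,V(T))$.

A framing anomaly is harmless. It multiplies the gluing formula by a factor which depends only on three Lagrangian subspaces of $H_1(T;\R)$ \cite[Chapter IV]{Tu2}. One of these is chosen once and for all. The other two are the kernels of the maps to $H_1(X;\R)$ and $H_1(Y;\R)$, which are always $\R e_2$ and $\R e_1$. So the factor does not depend on $X$ and $Y$.

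For a modular functor in the sense of \cite{AU}, the gluing axiom and the twice punctured sphere axiom show that $\dim V(T)$ is the number of labels.
\end{remark}

\section{The Borromean product}\label{sec:product}

\subsection{The symmetries of the Borromean rings}
Let $C_0\cup C_1\cup C_2\subset S^3$ be the Borromean rings, oriented in any way. Let $Q$ be their exterior, with boundary parametrizations $\varphi_i:T\to\partial_iQ$. We use the following classical facts. The components are unknotted and any two of them form an unlink. The interior of $Q$ is hyperbolic \cite{Th}. Surgery along the three Seifert longitudes gives the $3$-torus.

\begin{lemma}\label{sym}
Let $\pi$ be a permutation of $\{0,1,2\}$ and let $\varepsilon_0,\varepsilon_1,\varepsilon_2\in\{\pm1\}$. There is an orientation preserving diffeomorphism $g$ of $Q$ with $g\circ\varphi_i$ isotopic to $\varphi_{\pi(i)}\circ\varepsilon_i$ for all $i$ if and only if
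\[ \operatorname{sgn}(\pi)\,\varepsilon_0\varepsilon_1\varepsilon_2=1 . \]
\end{lemma}

\begin{proof}
Such a $g$ preserves the longitudes up to sign, so it extends to an orientation preserving diffeomorphism of the $3$-torus. The three meridians are a basis of the first homology of this torus, and $g$ acts on them by the signed permutation matrix given by $\pi$ and the $\varepsilon_i$. The degree of a self-map of a torus is its determinant on first homology. This proves that the condition is necessary.

For the converse, note that an orientation preserving diffeomorphism of $(S^3,C_0\cup C_1\cup C_2)$ gives such a $g$, where $\varepsilon_i=-1$ exactly when $C_i$ is mapped to $C_{\pi(i)}$ with reversed orientation.

Realize the rings as the three ellipses
\[ \{z=0,\ 4x^2+y^2=4\},\quad \{x=0,\ 4y^2+z^2=4\},\quad \{y=0,\ 4z^2+x^2=4\}. \]
The half-turn about a coordinate axis preserves each ellipse and reverses exactly two of them. This gives all the required cases with $\pi=\mathrm{id}$.

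Next realize the rings as the closure of the braid $(\sigma_1\sigma_2^{-1})^3$, with the six crossings equally spaced around the braid axis. The rotation of order three about this axis permutes the components cyclically. The half-turn about a line which meets the axis perpendicularly and passes through a crossing also preserves the link. It conjugates the rotation to its inverse, so it induces a transposition of the components. Hence every permutation occurs with some signs. These signs satisfy the necessary condition, and composing with the first half-turns gives all other signs which satisfy it.
\end{proof}

\subsection{The product}
For $X,Y\in\K$, let $X*Y$ be obtained by splicing $X$ to $\partial_1Q$ and $Y$ to $\partial_2Q$. Its boundary is parametrized by $\varphi_0$.

The group $H_1(Q)$ is free on the meridians, and the longitudes vanish in it. By the Mayer--Vietoris sequence, $X*Y$ is a knot manifold. If $X$ and $Y$ are patterns, then the underlying manifold of $X*Y$ is the exterior of the unknot $C_0$, so $X*Y$ is a pattern. The same remarks apply when we splice elements of $\K$ to any two of the three boundary tori of $Q$.

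\begin{lemma}\label{rel}
For all $X,Y\in\K$ we have
\[ \iota(X*Y)\;\cong\;(\iota X)*Y\;\cong\; X*(\iota Y)\;\cong\; Y*X . \]
\end{lemma}

\begin{proof}
By Lemma \ref{sym} there is a diffeomorphism of $Q$ which is $-1$ on $\partial_0Q$ and $\partial_1Q$ and the identity on $\partial_2Q$. Extend it by the identity of $X$ and of $Y$. The result is a diffeomorphism $X*Y\to(\iota X)*Y$ which is $-1$ on the boundary. Thus $\iota(X*Y)\cong(\iota X)*Y$. In the same way $\iota(X*Y)\cong X*(\iota Y)$.

Finally, Lemma \ref{sym} gives a diffeomorphism which exchanges $\varphi_1$ and $\varphi_2$ and is $-1$ on $\partial_0Q$. It shows that $\iota(X*Y)\cong Y*X$.
\end{proof}

\begin{proposition}\label{alt}
For $X,Y\in\K$ there are linear endomorphisms $A_X$ and $B_Y$ of $V_Z$, depending only on $X$ and only on $Y$ respectively, such that
\[ \delta(X*Y)=A_X(\delta Y)=B_Y(\delta X). \]
Moreover $B_Y(\delta Y)=0$.
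\end{proposition}

\begin{proof}
For $W\in\K$ let $C(Y,W)\in\K$ be obtained by splicing $Y$ to $\partial_2Q$ and $W$ to $\partial_0Q$, with boundary parametrized by $\varphi_1$. Define a linear map on $k^\K$ by
\[ (B_Yf)(W)=f(C(Y,W)). \]
Since $(X*Y)\bowtie W=X\bowtie C(Y,W)$, we have $B_Y[X]=[X*Y]$. In particular $B_Y$ preserves $V_Z$. In the same way we obtain $A_X$ with $A_X[Y]=[X*Y]$.

The two formulas for $\delta(X*Y)$ now follow from the first two isomorphisms of Lemma \ref{rel}. The last isomorphism gives $\iota(Y*Y)\cong Y*Y$, so $B_Y(\delta Y)=\delta(Y*Y)=0$.
\end{proof}

\section{The elimination identity}\label{sec:elim}

Let $X_0,\dots,X_d\in\K$. We define $X_j^{(r)}$ for $0\leq r\leq j\leq d$ by
\begin{equation}\label{rec}
X_j^{(0)}=X_j,\qquad X_j^{(r+1)}=X_j^{(r)}*X_r^{(r)}\quad (r<j),
\end{equation}
and we put $W(X_0,\dots,X_d)=X_d^{(d)}$. For example,
\[ W(X_0,X_1,X_2)=(X_2*X_0)*(X_1*X_0). \]
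This definition does not involve $Z$.

\begin{theorem}\label{elim}
If $\delta X_0,\dots,\delta X_d$ are linearly dependent in $V_Z$, then
\[ \delta W(X_0,\dots,X_d)=0 . \]
\end{theorem}

\begin{proof}
Let $U_r\subset V_Z$ be the span of the vectors $\delta X_j^{(r)}$ with $r\leq j\leq d$. By hypothesis $\dim U_0\leq d$. We claim that for $r<d$ either $U_{r+1}=0$ or $\dim U_{r+1}<\dim U_r$.

Put $Y=X_r^{(r)}$. By Proposition \ref{alt}, for $j>r$ we have
\[ \delta X_j^{(r+1)}=A_{X_j^{(r)}}(\delta Y)=B_Y\big(\delta X_j^{(r)}\big). \]
If $\delta Y=0$, the first expression shows that $U_{r+1}=0$. If $\delta Y\neq0$, the second shows that $U_{r+1}\subset B_Y(U_r)$. In that case $B_Y$ kills the non-zero vector $\delta Y\in U_r$, so the dimension drops. This proves the claim.

By induction $\dim U_r\leq d-r$. Hence $U_d=0$, which is the assertion.
\end{proof}

Choose one more element $X_{d+1}\in\K$ and write $W=W(X_0,\dots,X_d)$. The splice $W\bowtie X_{d+1}$ is assembled from $2^d-1$ copies of $Q$ and $2^d+1$ copies of the $X_j$. Let $\mathcal T_d$ be the dual tree of this decomposition. Its trivalent vertices are the copies of $Q$, and we label a leaf by $j$ if it is a copy of $X_j$. The splice $\iota W\bowtie X_{d+1}$ has the same pieces and the same labelled tree.

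\begin{lemma}\label{tree}
The only label preserving automorphism of $\mathcal T_d$ is the identity.
\end{lemma}

\begin{proof}
The label $d+1$ occurs only once, so we may take that leaf as a root. By induction on $r$, the tree of $X_j^{(r)}$ contains the label $j$, and all its other labels are smaller than $r$.

At a trivalent vertex, the two branches leading away from the root are the trees of $X_j^{(r)}$ and $X_r^{(r)}$ for some $j>r$. The first contains the label $j$ and the second does not. So they cannot be exchanged, and induction on the distance from the root finishes the proof.
\end{proof}

\section{The homology spheres}\label{sec:mfds}

\subsection{The choice of knots}
For $j\geq0$ let $K_j$ be the pretzel knot $P(3,5,2j+7)$, with either orientation. We need four properties of these knots.
\begin{enumerate}
\item $K_j$ is not invertible. Indeed, Trotter \cite{Tr} proved that $P(p,q,r)$ is not invertible when $p,q,r$ are distinct odd integers greater than $1$.
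\item $K_j$ has non-zero signature. The standard genus one Seifert surface of $P(p,q,r)$ has, up to sign, the symmetrized Seifert matrix
\[ \begin{pmatrix}p+q&q\\ q&q+r\end{pmatrix}, \]
which is definite.
\item The determinant of this matrix is $71+16j$. Hence the exteriors of the $K_j$ are pairwise non-homeomorphic.
\item $K_j$ is hyperbolic. It is alternating, it is prime because it has genus one, and it is not a torus knot because it has genus one and is not a trefoil. Menasco \cite{Me} proved that such knots are hyperbolic.
\end{enumerate}

In this section $X_j$ is the exterior of $K_j$ and $W=W(X_0,\dots,X_d)$.

\begin{definition}
We put $M_d=W\bowtie X_{d+1}$ and $M'_d=\iota W\bowtie X_{d+1}$.
\end{definition}

Both manifolds are integral homology spheres. They are unions of hyperbolic pieces along incompressible tori. Hence they are irreducible Haken manifolds, and the gluing tori form their JSJ decompositions. We will use that the JSJ decomposition is unique up to isotopy \cite{JS,Jo}.

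\subsection{The parity argument}

\begin{proposition}\label{distinct}
The manifolds $M_d$ and $M'_d$ are not homeomorphic.
\end{proposition}

\begin{proof}
Suppose they are. Then there is a diffeomorphism $h:M_d\to M'_d$, and after an isotopy it maps JSJ pieces to JSJ pieces. By property (3) it induces a label preserving automorphism of $\mathcal T_d$. By Lemma \ref{tree}, it maps each piece $P$ of $M_d$ to the same piece of $M'_d$, preserving each boundary torus of $P$.

Consider a boundary torus $F$ of $P$, with the parametrization coming from $P$. The kernel of $H_1(F)\to H_1(P)$ is $\Z e_2$. The kernel of the map to the homology of the neighbouring piece is $\Z e_1$, both in $M_d$ and in $M'_d$. Hence $h$ acts on $H_1(F)$ by a diagonal matrix with entries $\pm1$.

In particular the restriction of $h$ to each knot exterior preserves the meridian up to sign, and so extends to $S^3$. By property (2), $h$ preserves orientation. It therefore acts on $H_1(F)$ as a scalar $\varepsilon(P,F)\in\{\pm1\}$.

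We compute the product of all the signs $\varepsilon(P,F)$ in two ways.

First we group the factors by pieces. If $P$ is a knot exterior, its single sign is $+1$ by property (1). If $P$ is a copy of $Q$, the product of its three signs is $+1$ by Lemma \ref{sym}. So the total product is $+1$.

Next we group the factors by tori. Each torus $F$ bounds two pieces $P_1$ and $P_2$. If $F\neq\partial W$, the gluing maps along $F$ in $M_d$ and $M'_d$ are equal, so $\varepsilon(P_1,F)=\varepsilon(P_2,F)$. If $F=\partial W$, the gluing maps differ by $-1$, so $\varepsilon(P_1,F)=-\varepsilon(P_2,F)$. So the total product is $-1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
If $Z$ has splice rank at most $d$, then the $d+1$ vectors $\delta X_0,\dots,\delta X_d$ are linearly dependent. By Theorem \ref{elim} we have $\delta W=0$. Evaluating this function at $X_{d+1}$ gives $Z(M_d)=Z(M'_d)$. The manifolds are distinct by Proposition \ref{distinct}.
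\end{proof}

\begin{proof}[Proof of Corollary \ref{AllDim}]
Put $m=n-3$ and let $T^m$ be the $m$-torus. If $Z$ is an $n$-dimensional TQFT, then $M\mapsto Z(M\times T^m)$ is the invariant of a three-dimensional TQFT. Choose $d$ at least as large as the dimension of the torus space of each of the finitely many theories obtained in this way. By Proposition \ref{TQFTrank} and Theorem \ref{Main}, each of the given TQFTs agrees on $M_d\times T^m$ and $M'_d\times T^m$. These manifolds are aspherical, since closed Haken manifolds are aspherical.

A Haken manifold whose fundamental group has non-trivial centre is Seifert fibred \cite{Wa1}. Our manifolds have hyperbolic JSJ pieces, so $\pi_1(M_d)$ and $\pi_1(M'_d)$ have trivial centre. If the two products were homotopy equivalent, dividing their fundamental groups by the centres would give $\pi_1(M_d)\cong\pi_1(M'_d)$. Closed Haken manifolds with isomorphic fundamental groups are homeomorphic \cite{Wa2}. This contradicts Proposition \ref{distinct}.
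\end{proof}

\section{The links}\label{sec:links}

\subsection{The construction}
In this section $\K$ is the set of patterns. For $j\geq0$ let $X_j$ be the solid torus containing the closure of the two-strand braid $\sigma_1^{2j+3}$, oriented so that its homology class is $2e_1$.

In coordinates $S^1\times D^2\subset\bC^2$ this knot is a curve
\[ t\mapsto\big(e^{2it},\tfrac12e^{\pm(2j+3)it}\big). \]
Complex conjugation of both coordinates is an orientation preserving diffeomorphism of the solid torus. It is $-1$ on the boundary and it reverses this curve. So $\iota X_j$ is isomorphic to $X_j$ with the orientation of the knot reversed.

\begin{definition}
With $W=W(X_0,\dots,X_d)$ we put $L_d=W\bowtie X_{d+1}$ and $L'_d=\iota W\bowtie X_{d+1}$.
\end{definition}

By \eqref{splice}, $L'_d$ is obtained from $L_d$ by reversing the component which lies in $X_{d+1}$.

\begin{proposition}\label{distinctlinks}
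The unordered oriented links $L_d$ and $L'_d$ are not isotopic.
\end{proposition}

\begin{proof}
We first identify the components. Suppose we erase all components of $L_d$ but one, which lies in a copy of $X_j$. Any two of the Borromean rings form an unlink, and the splicing uses Seifert longitudes. So what remains is the pattern $X_j$ placed in an unknotted, untwisted solid torus. It is a $(2,2j+3)$ torus knot, and its determinant $2j+3$ determines $j$.

The exterior of $L_d$ is a union of copies of $Q$ and of cable spaces, glued along incompressible tori. No two cable spaces are adjacent. These tori therefore form the JSJ decomposition, and its dual tree is $\mathcal T_d$. The same holds for $L'_d$.

Suppose that $h$ is an orientation preserving diffeomorphism of $S^3$ which maps $L_d$ to $L'_d$ as oriented links. After an isotopy it preserves the decomposition. It preserves the labels of the leaves, since these are determined by the knot types of the components. By Lemma \ref{tree}, it maps each copy of $Q$ to itself and each solid torus $X_j$ to itself.

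We regard these copies of $Q$ and these solid tori as the pieces of $S^3$. As in the proof of Proposition \ref{distinct}, $h$ acts on each boundary torus $F$ of each piece $P$ by a sign $\varepsilon(P,F)$. If $P$ is one of the solid tori, then $h$ fixes the class $2e_1\in H_1(P)$ of the oriented knot inside it, so the sign is $+1$. If $P$ is a copy of $Q$, the product of its signs is $+1$ by Lemma \ref{sym}. Hence the product of all signs is $+1$. Grouping the signs by tori shows, as before, that the product is $-1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Links}]
Let $I$ have twist order at most $d$, with coefficients $c_0,\dots,c_d$. For every pattern $Y$, the link $X_j\bowtie Y$ is obtained from $X_0\bowtie Y$ by inserting $j$ positive full twists in two equally oriented strands of one component. Therefore $\sum_jc_j[X_j]=0$ in $V_I$.

By \eqref{splice} we have $[\iota X_j](Y)=[X_j](\iota Y)$. Hence also $\sum_jc_j[\iota X_j]=0$, and so $\sum_jc_j\,\delta X_j=0$. Theorem \ref{elim} gives $\delta W=0$, and evaluating at $X_{d+1}$ gives $I(L_d)=I(L'_d)$. The links are distinct by Proposition \ref{distinctlinks}.
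\end{proof}

\subsection{The $SU(N)$ theory}

\begin{lemma}\label{order}
Let $\lambda$ be an object of a $k$-linear ribbon category with $\End(\mathbf 1)=k$, and suppose that $\dim\End(\lambda\otimes\lambda)\leq d$. Then the invariant of zero-framed oriented links with all components labelled by $\lambda$ has twist order at most $d$.
\end{lemma}

\begin{proof}
Let $c$ be the braiding of $\lambda$ with itself and let $\theta$ be its twist. A positive full twist of two strands of one component raises the blackboard framing of that component by two. So inserting it and restoring the zero framing amounts to inserting
\[ u=c^2\circ(\theta^{-2}\otimes\mathrm{id})\in\End(\lambda\otimes\lambda). \]
Inserting $i$ full twists amounts to inserting $u^i$. The elements $1,u,\dots,u^d$ are linearly dependent, and the link invariant is linear in the inserted morphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{SUN}]
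The $SU(N)$ theory at level $K$ is given by Blanchet's modular category $H^{SU(N)}_K$ \cite{Bl}. The main theorem of \cite{AU} identifies its modular functor with that of the conformal blocks.

By the construction of this category, recalled in \cite[section 3]{AU}, the space $\End(\lambda\otimes\lambda)$ is a subquotient of the Hecke algebra on $2|\lambda|$ strands. If $|\lambda|\leq n$, its dimension is therefore at most $(2n)!$, whatever $N$ and $K$ are. The result follows from Lemma \ref{order} and Theorem \ref{Links}.
\end{proof}

\end{document}
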